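\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\srb}{\mu_{\mathrm{SRB}}}
\newcommand{\tmin}{\tau_{\min}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[Maximal entropy for all Sinai billiard flows]{Measure of maximal entropy and periodic orbits for all Sinai billiard flows}
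\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a Markov structure read directly from itineraries, we prove that every two-dimensional Sinai billiard flow, with finite or infinite horizon, has a unique measure of maximal entropy (MME), which is Bernoulli. The number of periodic orbits of length at most $s$ is asymptotic to $e^{hs}/(hs)$, where $h$ is the topological entropy, and these orbits equidistribute to the MME. No bound on the recurrence to singularities is assumed. We also show that the MME of every finite horizon Sinai billiard map is Bernoulli and mixes exponentially.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Background}
For a continuous flow $\Phi^s$ on a compact metric space, the variational principle identifies the topological entropy $\htop(\Phi^1)$ with the supremum of the entropies $h_\nu(\Phi^1)$ of invariant probability measures. A maximiser is a measure of maximal entropy (MME). For geodesic flows in negative curvature, Bowen and Margulis showed that the MME is unique and mixing, and Margulis \cite{Ma} deduced the asymptotic number of closed geodesics. Uniqueness has since been proved under weaker forms of hyperbolicity, see for example \cite{Kn,CT}.

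\smallskip
Sinai billiards \cite{Si,CM} are uniformly hyperbolic, but they have singularities. The table $Q$ is the complement in $\mathbb T^2$ of finitely many disjoint convex scatterers, whose boundaries are $C^3$ with curvature $\cK>0$. The billiard flow $\Phi^s$ moves a particle at unit speed in $Q$, with specular reflections. It is continuous once incoming and outgoing vectors are identified. The collision map $T$ acts on $M=\partial Q\times[-\frac\pi2,\frac\pi2]$, and tangential collisions make it discontinuous. Let $\tau(x)$ be the time from $x$ to $Tx$, and let $\tmin=\inf\tau>0$. We say that the horizon is \emph{finite} if $\tau$ is bounded, and \emph{infinite} otherwise.

\smallskip
The following results all concern finite horizon. Baladi and Demers \cite{BD} constructed the unique MME of $T$ under a sparse recurrence condition, which involves an upper bound $s_0$ on the frequency of nearly tangential collisions. Building on \cite{Ca1}, Baladi, Carrand and Demers \cite{BCD} proved that the flow has a unique MME, which is Bernoulli, provided that
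\begin{equation}\label{sparse}
\htop(\Phi^1)\,\tmin>s_0\log 2\,.
\end{equation}
They point to equidistribution of orbits as an open problem. Without sparse recurrence, Lima, Obata and Poletti \cite{LOP} showed that $T$ has at most one adapted MME, and Carrand \cite{Ca2} showed that both the map and the flow have at least one MME. Carrand also proved that $s_0$ can be taken arbitrarily small for generic tables, and that periodic points of $T$ then equidistribute. Most recently, Climenhaga and Day \cite{CD} proved that the MME of $T$ is always unique and multiply mixing. They do not treat the flow, and they leave the Bernoulli property open. Demers and Korepanov \cite{DK} obtained polynomial rates of mixing for this measure under sparse recurrence assumptions. The survey \cite{DL} asks whether the rate is exponential (Problem 8.1), and whether the flow has a unique MME when the horizon is infinite (part of Problem 8.5).

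\smallskip
This paper removes both \eqref{sparse} and the finite horizon assumption from the uniqueness theorem of \cite{BCD}. It answers the two questions above affirmatively, and it gives the asymptotic number and distribution of the periodic orbits of the flow.

\subsection{Results}
Let $I=[0,\infty)$ if the horizon is finite, and $I=(0,\infty)$ otherwise. For $t\in I$, set
\[
P(t)=\sup\Bigl\{h_\mu(T)-t\int\tau\,d\mu\Bigr\}\,,
\]
where $\mu$ ranges over the ergodic $T$-invariant probability measures with $\int\tau\,d\mu<\infty$.

\begin{theorem}\label{main}
For every Sinai billiard table and every $t\in I$, the number $P(t)$ is finite and is realised by a unique measure $\mu_t$. This measure is Bernoulli and gives positive mass to every nonempty open set. For each $\beta\in(0,1]$ there are $C,c>0$ such that
\[
\Bigl|\int f\cdot g\circ T^n\,d\mu_t-\int f\,d\mu_t\int g\,d\mu_t\Bigr|\le Ce^{-cn}\|f\|_{C^\beta}\|g\|_{C^\beta}\,,\quad\forall n\ge0\,,\ \forall f,g\in C^\beta(M)\,.
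\]
\end{theorem}

For finite horizon, $\mu_0$ is the MME of $T$. For the flow we obtain:

\begin{cor}\label{cormain}
For every Sinai billiard table, $h:=\htop(\Phi^1)$ is the unique zero of $P$, and
\[
\nu_*=\frac{\mu_h}{\int\tau\,d\mu_h}\otimes Leb
\]
is the unique MME of the flow. It is Bernoulli and has full support.
\end{cor}

Let $\Gamma(s)$ be the set of primitive periodic orbits $\gamma$ of the flow, of length $|\gamma|\le s$, which have at least one non-tangential collision.\footnote{This excludes only the closed straight lines. Orbits which also have tangential collisions are counted.}

\begin{theorem}\label{count}
For every Sinai billiard table and every continuous function $f$ on the phase space of the flow, we have, as $s\to\infty$,
\[
\#\Gamma(s)\sim\frac{e^{hs}}{hs}\,,\qquad
\frac1{\#\Gamma(s)}\sum_{\gamma\in\Gamma(s)}\frac1{|\gamma|}\int_\gamma f\longrightarrow\int f\,d\nu_*\,.
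\]
\end{theorem}

Condition \eqref{sparse} does fail for some finite horizon tables, see Remark~\ref{fails}. One conclusion of \cite{BCD} is \emph{not} extended here: we do not know whether $\mu_t$ is always adapted, that is, whether the logarithm of the distance to the singularities is always integrable. Under \eqref{sparse} and for $t\le h$, uniqueness identifies $\mu_t$ with the measure of \cite{BCD}, which is adapted. We also obtain no rate of mixing for the flow.

\smallskip
As in \cite{CD}, we work with itineraries. The new observation is a counting bound. The orbits which are singular at time zero form a one-parameter family, which their pasts and their futures each divide into intervals. The number of pairs (past, future) which occur is therefore at most the \emph{sum} of the number of pasts and the number of futures, rather than the product. No distance to the singularities enters this bound, which is why \eqref{sparse} is not needed.

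The rest of the strategy adapts known ideas. Obstructions are discarded by means of a pressure gap, as in \cite{CT}. The gap is turned into a tower with exponential tails, in the spirit of \cite{Y1,Cl,BCS}. Mixing of the smooth invariant measure connects the pieces, as in \cite{BD}. Periodic orbits are counted by Margulis' mixing argument \cite{Ma}.

\smallskip
Section~\ref{geo} contains the billiard geometry and the counting bound (Lemma~\ref{exposed}). In Section~\ref{prep} we define the \emph{cuts} of an itinerary. The first key lemma, Lemma~\ref{key1}, says that itineraries can be glued at cuts, and this gives a Markov coding. The second key lemma, Lemma~\ref{key2}, says that itineraries without cuts have small pressure. Theorem~\ref{main} and Corollary~\ref{cormain} are deduced from these two lemmas in Section~\ref{proofmain}, and Theorem~\ref{count} in Section~\ref{proofcount}.

\section{Notation. Cylinders. Exposed Words}\label{geo}

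\subsection{Notation and Classical Facts}
We work in the plane, modulo $\mathbb Z^2$. Write $x=(r,\vf)$, where $r$ is counterclockwise arclength on a scatterer. Let $\alpha(r)$ be the angle of the outward normal, so that $d\alpha/dr=\cK$. The outgoing direction is $\theta=\alpha(r)+\vf$, and if $Tx=(r',\vf')$ then also $\theta=\alpha(r')-\vf'-\pi$. A variation of $x$ displaces the ray, at distance $s$, by $\cos\vf\,dr+s\,d\theta$ to its left. Hence
\begin{equation}\label{DT}
-\cos\vf'\,dr'=\cos\vf\,dr+\tau\,d\theta\,,\qquad d\vf'=\cK(r')\,dr'-d\theta\,.
\end{equation}

A shortest segment between two scatterers is an orbit of period two, with flight time $\tmin$. Fix one such orbit. Put $\delta_0=\min\{\tmin,1/\max\cK\}/100$, and divide $\partial Q$ into finitely many open \emph{arcs} of length at most $\delta_0$, with division points off that orbit. Let $\cS\subset M$ be the union of the horizontal lines $|\vf|=\pi/2$ and of the vertical lines over the division points. Let $X$ be the set of points whose full orbit avoids $\cS$.

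On each box $J\times(-\frac\pi2,\frac\pi2)$, where $J$ is an arc, we use two partial orders:
\[
x\le y\iff r_x\le r_y\,,\ \vf_x\le\vf_y\,;\qquad\quad x\preceq y\iff r_x\le r_y\,,\ \vf_x\ge\vf_y\,.
\]
Any two points of a box are comparable for at least one of them. A path is \emph{increasing} if it is monotone for $\le$, in either direction, and \emph{decreasing} if it is monotone for $\preceq$. A set is \emph{convex} for an order if it contains every point lying between two of its points. Time reversal $(r,\vf)\mapsto(r,-\vf)$ conjugates $T$ to $T^{-1}$ and exchanges the two orders.

The following facts, and their time reversals, hold for both kinds of horizon. See \cite{Si}, \cite[Chapters 4--6]{CM} and \cite{Ch}. Throughout, $C$ denotes a constant which may change from line to line.
\begin{itemize}
\item[(B1)] There is $\Lambda>1$ such that $\|DT^nv\|\ge C^{-1}\Lambda^n\|v\|$ whenever $v=(dr,d\vf)$ satisfies $dr\,d\vf\ge0$. (By \eqref{DT}, such a vector enters the unstable cone in one step.)
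\item[(B2)] If $W$ is a line of $\cS$ or an unstable curve, and $n\ge1$, then $T^nW$ is a countable union of points and strictly increasing curves. So only countably many points of $W$ visit $\cS$ at a positive time.
\item[(B3)] The probability measure $\srb$ proportional to $\cos\vf\,dr\,d\vf$ is invariant and mixing, and $\int\tau\,d\srb<\infty$. Its suspension, the Liouville measure, is mixing for the flow.
\item[(B4)] If $\srb(Y)=1$ and $W$ is a $C^2$ unstable curve, then for Lebesgue almost every $z\in W$ there is $y\in Y$ with $d(T^kz,T^ky)\le C\Lambda^{-k}$ for all $k\ge0$. (This is the existence of stable manifolds together with their absolute continuity, \cite[\S5.8, \S5.12]{CM}.)
\end{itemize}
The set $X$ has full $\srb$ measure, so it is dense. By (B2) and recurrence, an ergodic measure which is not carried by $X$ is carried by a periodic orbit.

\subsection{Letters and Cylinders}
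A \emph{letter} is a pair of arcs $a=(J,J')$, up to translation, such that the open set
\[
A_a=\bigl\{x\in J\times(-\tfrac\pi2,\tfrac\pi2):\ Tx\in J'\times(-\tfrac\pi2,\tfrac\pi2)\bigr\}
\]
is nonempty. The segments travelled by points of $A_a$ are the \emph{flights} of $a$. Put $\ell(a)=\inf_{A_a}\tau$, so that $0\le\tau-\ell(a)\le2\delta_0$ on $A_a$. There are $O(K^2)$ letters with $\ell(a)\le K$.

Fix a letter $a$, with arcs on the scatterers $\OO$ and $\OO'$. Choose Cartesian coordinates $(\xi,\eta)$ in which one flight is $[0,l]\times\{0\}$, and let $B=[-2\delta_0,l+2\delta_0]\times[-2\delta_0,2\delta_0]$. Any segment from $J$ to $J'$ has slope at most $1/49$ in modulus, and its line crosses $B$ from left to right. A third scatterer can meet $B$ only over the middle range $90\delta_0\le\xi\le l-90\delta_0$. It contains a disc of radius $100\delta_0$, so if it meets $B$ then it meets the top or the bottom of $B$. Its intersection with $B$ is convex, so it lies above all flights of $a$, or below all of them. Consequently:
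\begin{equation}\label{free}
\begin{split}
&\text{a segment from $J$ to $J'$ which lies between two flights of $a$}\\
&\text{over the middle range meets no third scatterer.}
\end{split}
\end{equation}

We write $\Delta$ for the value of a coordinate at $y$ minus its value at $x$.

\begin{lemma}[Paths of Flights]\label{paths}
Let $x,y\in A_a$.

(a) A path from $x$ to $y$ in $J\times(-\frac\pi2,\frac\pi2)$, along which $r$ and $\theta$ are nondecreasing, stays in $A_a$. Along it, $r'$ and $\vf'$ are nonincreasing.

(b) Suppose that the two flights cross at an interior point, and $\Delta\theta>0$. Rotation about this point gives a path in $A_a$ from $x$ to $y$, along which $\vf$ increases and $r,r',\vf'$ decrease.

(c) If $\Delta r\,\Delta\theta<0$ and $\Delta r'\,\Delta\theta<0$, then the two flights cross at an interior point.
\end{lemma}

\begin{proof}
On a box, $\theta$ varies by at most $\pi+1/100$. Since the two flights are almost horizontal, $|\Delta\theta|<1/20$.

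(a) The displacement $\cos\vf\,dr+s\,d\theta$ is nonnegative for $s\ge0$. So, over $\xi\ge\delta_0$, each intermediate ray lies above the line of $x$ and below the line of $y$. Both flights enter $\OO'$ transversally. Hence, near $J'$, the scatterer $\OO'$ has interior points below the first line and above the second. By convexity, each intermediate ray meets the interior of $\OO'$.

Apply \eqref{DT} to its first intersection with $\OO'$, ignoring the other scatterers. We see that $r'$ and $\vf'$ are nonincreasing. The angle $\alpha(r')=\vf'+\theta+\pi$ varies by less than $\pi+1/20$. So $r'$ goes from $r'_x$ to $r'_y$ inside $J'$, and not around $\OO'$. Now apply \eqref{free}.

(b) The intermediate lines lie between the two given lines. As in (a), they meet the interiors of $\OO$ and $\OO'$, on either side of the crossing point. If that point is at distance $s\in(0,\tau)$ from $\OO$, then $\cos\vf\,dr=-s\,d\theta$. Together with \eqref{DT} this gives the four signs. We conclude as in (a), at both ends.

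(c) We may assume $\Delta\theta<0$, so that $\Delta r>0$ and $\Delta r'>0$. For $r\in[r_x,r_y]$ and $\theta\in\{\theta_x,\theta_y\}$, we have $\theta-\alpha(r)\in[\vf_y,\vf_x]$, so the cosine of this angle is positive. Thus the boundary between $r_x$ and $r_y$ moves upwards relative to both lines. Similarly $\alpha(r')-\theta-\pi\in[\vf'_x,\vf'_y]$ for $r'\in[r'_x,r'_y]$, so the boundary between $r'_x$ and $r'_y$ moves downwards relative to both lines. The endpoints of each flight therefore lie on opposite sides of the line of the other.
\end{proof}

For a word $w=w_{[i,j]}=w_i\cdots w_j$ with $i\le0\le j+1$, define the open \emph{cylinder}
\[
C(w)=\{x:\ T^kx\in A_{w_k}\,,\ i\le k\le j\}\,.
\]
It is a \emph{future} cylinder if $i=0$, and a \emph{past} cylinder if $j=-1$. The word is \emph{admissible} if $C(w)\neq\emptyset$. We write $|w|$ for its length, and we shift indices freely. Each $x\in X$ has an \emph{itinerary} $(x_k)_{k\in\mathbb Z}$, defined by $T^kx\in A_{x_k}$.

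For admissible $w=w_{[0,n)}$, put $\tau(w)=\inf_{C(w)}\Sigma_n\tau$, where $\Sigma_n\tau=\sum_{k<n}\tau\circ T^k$. Then $\tau(uv)\ge\tau(u)+\tau(v)$ and $\tau(w)\ge n\tmin$. For $t\in I$, the sums over admissible words
\[
Z_n(t)=\sum_{|w|=n}e^{-t\tau(w)}\,,\qquad Z_0(t)=1\,,
\]
are finite and submultiplicative.

\begin{lemma}[Cylinders]\label{cyl}
(a) A future cylinder of length $n$ is convex for $\le$. An increasing arc in it has increasing images under $T,\dots,T^n$, and has length at most $C\Lambda^{-n}$. The time-reversed statements hold for past cylinders.

(b) The cylinder $C(w_{[-m,m)})$ has diameter at most $C\Lambda^{-m}$. On $C(w_{[-m,n+m)})$, the sum $\Sigma_n\tau$ oscillates by at most $C\Lambda^{-m}$, for all $m\ge0$ and $n\ge1$.

(c) Every cylinder is connected.
\end{lemma}

\begin{proof}
(a) Iterate Lemma~\ref{paths}(a). The $n$-th image of the arc is an increasing arc in a box, so its length is bounded, and (B1) applies.

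(b) Two points of the cylinder are comparable for one of the orders. So the segment between them lies in the future or the past cylinder, and (a) applies. For the second claim, sum the bound $|\Delta\tau|\le|\Delta r|+|\Delta r'|$ along the orbit.

(c) Let $x,y\in C(w_{[0,n)})$. For $0\le k\le n$, let $\Delta r_k$ and $\Delta\theta_k^\pm$ be the differences of $r$ and of $\theta^\pm=\alpha(r)\pm\vf$ between $T^ky$ and $T^kx$. Call $k$ \emph{forward} if $k=n$ or $\Delta r_k\Delta\theta_k^+\ge0$. Call it \emph{backward} if $k=0$ or $\Delta r_k\Delta\theta^-_k\ge0$. Since $\theta^++\theta^-=2\alpha$, each $k$ is of at least one type.

If some $k$ is of both types, join $T^kx$ to $T^ky$ by a straight segment in the coordinates $(\alpha,\vf)$. By Lemma~\ref{paths}(a), its time reversal, and part (a) above, this path follows the whole word $w$.

Otherwise some $k$ is not forward while $k+1$ is not backward. Since $\Delta\theta^-_{k+1}=\Delta\theta_k^+$, Lemma~\ref{paths}(c) shows that the $k$-th flights cross. The path of Lemma~\ref{paths}(b) is decreasing at time $k$ and increasing at time $k+1$. By (a), it follows $w$.
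\end{proof}

\subsection{Exposed Words}
An admissible word $w=w_{[-m,m]}$, of \emph{radius} $m$, is \emph{exposed} if the closure of $C(w)$ is not contained in $A_{w_0}$. A subword of an exposed word with the same centre is exposed. If $x\in X$, then $x_{[-m,m]}$ is not exposed for large $m$, by Lemma~\ref{cyl}(b).

\begin{lemma}[Counting Exposed Words]\label{exposed}
For each $t\in I$ there is $C_t$ such that
\[
\sum_{w\ \mathrm{exposed\ of\ radius}\ m}e^{-t\tau(w)}\le C_t\,e^{-tm\tmin}Z_m(t)\,,\qquad\forall m\ge0\,.
\]
\end{lemma}

\begin{proof}
Fix the central letter $a$. We use the following positive continuous functions $g$ on $A_a$. Eight of them are the distances from $r,\vf,r',\vf'$ to the endpoints of their ranges. The others are the \emph{clearances}: for each third scatterer meeting $B$, the least vertical distance from the flight to the part of that scatterer in $B$. There are $O(\ell(a))$ functions in all. A set on which they are all bounded away from zero has compact closure in $A_a$.

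We claim that each level set of each $g$ can be linearly ordered so that $x$ is monotone for $\preceq$ and $Tx$ is monotone for $\le$. For the first eight functions, this follows from Lemma~\ref{paths}(a) and its time reversal. Next, consider two distinct flights with the same clearance. At the abscissa where one of them attains its clearance, the other is at least as far from the scatterer. So the two flights cross in the middle range, and by Lemma~\ref{paths}(b) we may order the level set by $\theta$.

If $w$ is exposed and $w_0=a$, some $g$ has infimum zero on $C(w)$. As $C(w)$ is connected, $g$ takes all small positive values on it. Consider any finite family of such words with the same $g$. Choose a point in each of their cylinders, all in one level set of $g$, and order the words accordingly.

By Lemma~\ref{cyl}(a), the words with a given past $w_{[-m,-1]}$ are consecutive in this order. So are the words with a given future $w_{[1,m]}$. Two consecutive words differ in their past or in their future. Hence every word is the first one with its past, or the first one with its future. The family thus has total weight at most $2e^{-t\ell(a)}e^{-tm\tmin}Z_m(t)$. Sum over $g$ and $a$, using $\sum_a\ell(a)e^{-t\ell(a)}<\infty$.
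\end{proof}

\section{Preparations}\label{prep}

\subsection{Cuts and Links}
Fix an integer $N\ge1$ and a number $L>0$. Both will be taken large. An admissible word is \emph{slow} if $\sum_k\ell(w_k)\ge L|w|$. It is \emph{bad} if it is slow, or exposed of radius at least $N$.

\begin{definition}[Cuts, Vertices, Links]
Let $w$ be an admissible word or an itinerary. A position $c$ is \emph{blocked} if it lies in an exposed subword of radius at least $N$, or is an endpoint of a slow subword. It is a \emph{cut} if it is not blocked and $w_{[c-2N,c+2N]}$ is defined. This last word is then called a \emph{vertex}.

A \emph{link} is an admissible word $e=e_{[-2N,n+2N]}$, with $n\ge1$, whose cuts are exactly $0$ and $n$. It goes from its vertex at $0$ to its vertex at $n$. Its \emph{body} is $e_{[0,n)}$, and we put $R(e)=n$.
\end{definition}

The letters of a vertex satisfy $\ell<(2N+1)L$. So the set $\cV$ of vertices is finite. A path of links \emph{spells} a sequence of letters, obtained by overlapping consecutive links on their common vertex. The centres of these vertices are the \emph{junctions}. The body of a finite path is the concatenation of the bodies of its links.

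Call a position \emph{safe} in $w$ if it is the centre of a subword which is not exposed. By induction along the orbit, using that $T$ is a homeomorphism on each $A_a$, we have for $i\le0\le j+1$:
\begin{equation}\label{safe}
\text{if all positions in $[i,j]$ are safe in $w$, then }\overline{C(w)}\subset C(w_{[i,j]})\,.
\end{equation}

\begin{lemma}\label{cuts}
(a) Every blocked position is blocked by a subword containing no cut. In particular, if $c<c'$ are consecutive cuts, then $w_{[c-2N,c'+2N]}$ is a link.

(b) If $c<c'$ are cuts, all positions in $[c,c']$ are safe in $w_{[c-N,c'+N]}$. All positions in $[-N,N]$ are safe in a vertex $v_{[-2N,2N]}$.

(c) If a bi-infinite path of links spells an itinerary, the cuts of this itinerary are exactly the junctions.
\end{lemma}

\begin{proof}
(a) An exposed subword of radius at least $N$ contains no cut. Suppose that $j$ is blocked by a slow word $w_{[j,j']}$, and let $c$ be the first cut in it. As $w_{[c,j']}$ is not slow, $w_{[j,c)}$ is slow. Slow words ending at $j$ are treated symmetrically.

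(b) For $k\in[c,c']$, the word centred at $k$ of radius
\begin{equation}\label{radius}
\max\{N,\min\{k-c,c'-k\}\}
\end{equation}
lies in $[c-N,c'+N]$ and contains a cut. So it is not exposed. In a vertex, use the words of radius $N$.

(c) The other positions are already blocked within their links. Suppose that an exposed word of radius at least $N$ contains a junction, and let its centre $k$ lie between the consecutive junctions $c$ and $c'$. Its radius is at least \eqref{radius}, which contradicts the proof of (b) applied to that link. Finally, a subword starting at a junction is a concatenation of initial parts of bodies, none of which is slow. Subwords ending at a junction are treated symmetrically.
\end{proof}

\subsection{First Key Lemma}
For a vertex $v$, put $D^+(v)=C(v_{[0,N]})$ and $D^-(v)=C(v_{[-N,-1]})$. A \emph{$u$-crossing} of $v$ is a compact increasing arc in $D^-(v)$ which meets $D^+(v)$, and whose endpoints are not in $D^+(v)$. An \emph{$s$-crossing} of $v$ is a compact decreasing arc in $D^+(v)$ which meets $D^-(v)$, and whose endpoints are not in $D^-(v)$.

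\begin{lemma}[Crossings]\label{cross}
(a) Any $u$-crossing and any $s$-crossing of the same vertex intersect.

(b) Let $w$ be admissible, with cuts at $0$ and $n>0$ and vertices $v$ and $v'$ there. Put $F=C(w_{[0,n+N]})$. Let $U\subset D^-(v)$ be a compact increasing arc which meets $F$, and whose endpoints are not in $F$. Then $U'=\overline{U\cap F}$ lies in $C(w_{[0,n)})$, and $T^nU'$ is a $u$-crossing of $v'$. The symmetric statement holds for decreasing arcs and $T^{-n}$.

(c) There is $n_0$ such that, if $w$ is as in (b), $n\ge n_0$ and $x\in C(w)$, then $T^nx$ lies on a $u$-crossing of $v'$, and $x$ lies on an $s$-crossing of $v$.
\end{lemma}

\begin{proof}
(a) Let the crossings be $U$ and $S$, with endpoints $u_-\le u_+$ and $s_-\preceq s_+$. As $D^+(v)$ is convex for $\le$ and meets $U$, no $z\in S$ satisfies $z\le u_-$ or $z\ge u_+$. By connectedness of $U$, each $z\in S$ is then $\preceq$-comparable with some point of $U$. So $S$ is covered by the closed sets
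\[
S_1=\{z\in S:\ z\preceq u\text{ for some }u\in U\}\,,\quad S_2=\{z\in S:\ u\preceq z\text{ for some }u\in U\}\,.
\]
As $D^-(v)$ is convex for $\preceq$, contains $U$ and meets $S$, we have $s_+\notin S_1$ and $s_-\notin S_2$. Hence both sets are nonempty, and they intersect. This gives $z\in S$ and $u',u''\in U$ with $u'\preceq z\preceq u''$. The points $u',u''$ are comparable for both orders, so they bound a horizontal or vertical segment. That segment lies in $U$ and contains $z$.

(b) By convexity, $U\cap F$ is an open subarc of $U$ whose endpoints are not in $F$. It lies in $C(w_{[-N,n+N]})$. By Lemma~\ref{cuts}(b) and \eqref{safe}, its closure $U'$ lies in $C(w_{[0,n)})$. As $U'\subset D^-(v)$, the image $T^nU'$ is a compact increasing arc in $D^-(v')$. A point of $U'$ is mapped into $D^+(v')$ exactly when it lies in $F$. The symmetric statement has the same proof.

(c) By Lemma~\ref{cuts}(b), \eqref{safe} and the finiteness of $\cV$, there is $\delta>0$ such that the closed $\delta$-neighbourhood of each $C(v)$ lies in $D^+(v)\cap D^-(v)$. Let $U$ be the vertical segment of length $2\delta$ centred at $x$. If $n_0$ is large, the endpoints of $U$ are not in $F$, by Lemma~\ref{cyl}(a). Now apply (b). The second claim is symmetric.
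\end{proof}

Call a link $e$ from $v$ to $v'$ \emph{proper} if some $x\in C(e)$ lies on a $u$-crossing of $v$, while $T^{R(e)}x$ lies on an $s$-crossing of $v'$. By Lemma~\ref{cross}(c):
\begin{equation}\label{deep}
\begin{split}
&\text{all links between consecutive cuts of an admissible word are proper,}\\
&\text{except possibly the first $n_0$ and the last $n_0$.}
\end{split}
\end{equation}
In particular, an itinerary with infinitely many cuts in both directions is spelled by a path of proper links.

\begin{lemma}[Markov Property]\label{key1}
Every bi-infinite path of proper links spells the itinerary of a unique point of $X$.
\end{lemma}

\begin{proof}
Let $e$ be a proper link from $v$ to $v'$, put $n=R(e)$, and let $U$ be any $u$-crossing of $v$. By Lemma~\ref{cross}(b), the $s$-crossing of $v'$ in the definition of properness pulls back to an $s$-crossing of $v$ contained in $F=C(e_{[0,n+N]})$. By Lemma~\ref{cross}(a), $U$ meets $F$. The endpoints of $U$ are not in $F$, because $F\subset D^+(v)$. So, by Lemma~\ref{cross}(b), a subarc of $U$ follows the body of $e$ and is mapped onto a $u$-crossing of $v'$.

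Iterating, we see that every finite subword of the spelled sequence $z$ is admissible. The compact sets $\overline{C(z_{[-m,m]})}$ therefore shrink to a single point. Every position of $z$ is safe, by Lemma~\ref{cuts}(b). By \eqref{safe}, the point has itinerary $z$.
\end{proof}

\subsection{The Coding}
Consider the directed graph whose vertex set is $\cV$ and whose edges are the proper links. It has finitely many vertices and countably many edges.

\begin{proposition}[Irreducibility]\label{graph}
Let $N$ and $L$ be large enough. Then $\srb$-almost every itinerary has infinitely many cuts in both directions, and exactly one strongly connected component $\cG$ of the graph contains a cycle.
\end{proposition}

\begin{proof}
If $x\pm(\ve,\ve)\in A_a$, then, by convexity, $A_a$ contains the square with these two corners. Also, each line of slope one meets $A_a$ in an interval. So the points of $A_a$ within $\ve$ of $\partial A_a$ have measure $O(\ve)$, uniformly in $a$. Treating separately the letters with $\ell(a)>\ve^{-1/3}$, by Markov's inequality, we get
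\begin{equation}\label{nbhd}
\srb\{x:\ d(x,\partial A_{x_0})\le\ve\}\le C\ve^{1/3}\,.
\end{equation}
So $x_{[-m,m]}$ is exposed with probability at most $C\Lambda^{-m/3}$. Using the maximal ergodic inequality for slow words, we find that position $0$ is blocked with probability at most
\[
C\sum_{k\in\mathbb Z}\Lambda^{-\max\{N,|k|\}/3}+\frac2L\int\tau\,d\srb\,.
\]
For large $N$ and $L$, this is less than one. By ergodicity, almost all itineraries then have infinitely many cuts in both directions, and they all use the same links, each infinitely often. These links lie in one component $\cG$.

Let $Y\subset X$ be a full measure set of such points $y$, along which the averages of $\ell$ converge to a limit less than $L$, and for which $d(T^ky,\partial A_{y_k})>\Lambda^{-|k|/2}$ when $|k|$ is large. The last property holds almost everywhere by \eqref{nbhd} and Borel--Cantelli.

Take any cycle of the graph. By Lemma~\ref{key1}, it spells the itinerary of a periodic point $p\in X$. The mean of $\ell$ along $p$ is less than $L$, because $p$ has cuts. Apply (B2) and (B4) to a small local unstable manifold of $p$. We obtain $z\in X$, $y\in Y$ and $k_0\ge0$ such that $z_k=p_k$ for $k<0$, and $z_k=y_k$ for $k\ge k_0$.

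We claim that all sufficiently late cuts of $y$, and all sufficiently early cuts of $p$, are cuts of $z$. Consider exposed subwords first. By Lemma~\ref{cuts}(b), those of $z$ and $y$ coincide when their centre is late enough. Those of $z$ and $p$ coincide when their centre is early enough, and then have bounded radius. The finitely many remaining centres also carry exposed words of bounded radius, since $z\in X$. So no exposed word blocks the positions in question.

Next, the sums of $\ell(z_k)-L$ over intervals $[j,k_0)$ are bounded above, while the sum over $[k_0,c]$ tends to $-\infty$ as $c\to\infty$. So a slow subword of $z$ with a late endpoint $c$ lies in $[k_0,\infty)$, and is a subword of $y$. The same argument applies to early positions and $p$. This proves the claim.

The links of $z$ are thus proper, and they give a path from the cycle to $\cG$. Exchanging stable and unstable curves gives a path from $\cG$ to the cycle.
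\end{proof}

From now on, $N$ and $L$ are this large. Let $\Sigma$ be the space of bi-infinite paths $\be=(e_i)$ in $\cG$, with the shift $\sigma$. Let $\pi(\be)\in X$ be the point spelled by $\be$, with the body of $e_0$ starting at position $0$. By Lemma~\ref{cuts}(c), $\pi$ is injective, and $\sigma$ corresponds to the first return to a cut. Put $R(\be)=R(e_0)$ and $\bar\tau=(\Sigma_R\tau)\circ\pi$. Then $\tmin R\le\bar\tau\le(L+2\delta_0)R$. By Lemma~\ref{cyl}(b), $\bar\tau$ is H\"older: it oscillates by at most $C\Lambda^{-k}$ when $e_{-k},\dots,e_k$ are fixed.

The tower over $\Sigma$ with height $R$ is a countable Markov shift $\widehat\Sigma$, with states $(e,j)$, $0\le j<R(e)$. We identify it with a $T$-invariant subset of $X$. By recurrence and Proposition~\ref{graph}, it carries every ergodic measure on $X$ whose typical itineraries have cuts. In particular it carries $\srb$, which is mixing and has no atoms. So $\widehat\Sigma$ is topologically mixing and is not a single cycle.

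The function $\tau$ may be unbounded on $\widehat\Sigma$. On the state $(e,j)$ we therefore define
\begin{equation}\label{roof}
\hat\tau=\tau-\ell(e_j)+\frac1{R(e)}\sum_{0\le i<R(e)}\ell(e_i)\,,
\end{equation}
where $e_i$ here denotes the $i$-th letter of the link $e$. This function is H\"older, takes values in $[\tmin,L+2\delta_0]$, and has the same sum as $\tau$ over each link. So the suspension of $\widehat\Sigma$ under $\hat\tau$ is the suspension of $\Sigma$ under $\bar\tau$. It is the restriction of the billiard flow to an invariant set.

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{cormain}}\label{proofmain}

\subsection{The Pressure}
For $t\in I$, let $P_*(t)=\lim\frac1n\log Z_n(t)=\inf\frac1n\log Z_n(t)$. The period two orbit shows that $P_*(t)\ge-t\tmin$. The function $P_*$ is convex, and $P_*(t)+t\tmin$ is nonincreasing.

Let $\mu$ be an ergodic measure on $X$ with $\int\tau\,d\mu<\infty$. The partition into letters is generating, and it has finite entropy because $\sum_ae^{-\ell(a)}<\infty$. Suppose that $\cW$ is a set of words such that, almost surely, $x_{[0,n)}\in\cW$ for all large $n$. The theorems of Shannon--McMillan--Breiman and Birkhoff then give
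\begin{equation}\label{SMB}
h_\mu(T)-t\int\tau\,d\mu\le\limsup_{n\to\infty}\frac1n\log\sum_{w\in\cW,\,|w|=n}e^{-t\tau(w)}\,.
\end{equation}
Ergodic measures not carried by $X$ are periodic, so for them the left-hand side is at most $-t\tmin$. In particular $P\le P_*$.

\begin{lemma}\label{hyp}
We have $P(t)>-t\tmin$ for all $t\in I$, and $P(t)>0$ for small $t>0$.
\end{lemma}

\begin{proof}
For large $N$ and $L$, the chosen period two orbit has cuts, so it is a cycle of $\widehat\Sigma$. Take an irreducible subshift of finite type in $\widehat\Sigma$ containing this cycle and another one. It has positive entropy, which gives the second claim. On it, the H\"older potential $-t\tau$ has a unique equilibrium state, which has full support \cite{Bo}. So its pressure strictly exceeds the value $-t\tmin$ given by the period two orbit.
\end{proof}

\subsection{Second Key Lemma}
Fix $t\in I$, and put $\omega(w)=e^{-t\tau(w)-|w|P_*(t)}$. Then $\omega(uv)\le\omega(u)\omega(v)$, and, summing over all admissible words,
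\begin{equation}\label{abscissa}
\sum_w\omega(w)e^{s|w|}<\infty\iff s<0\,.
\end{equation}
Let $\cD$ be the set of admissible words which have length at most $8N$, or in which at least a quarter of the positions lie in bad subwords.

\begin{lemma}[Pressure Gap]\label{key2}
There is $\ve>0$ such that, for $N$ and $L$ large enough,
\[
\sum_{w\in\cD}\omega(w)e^{\ve|w|}<\infty\,.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{hyp}, $\kappa=(P_*(t)+t\tmin)/8$ is positive. Put
\[
\ve=\kappa/16\,,\qquad H=\sum_u\omega(u)e^{-\ve|u|}\,,\qquad H'=\sum_{b\ \mathrm{bad}}\omega(b)e^{\kappa|b|}\,,
\]
where $u$ ranges over all admissible words, including the empty word. The number $H$ is finite and does not depend on $N$ or $L$.

By Lemma~\ref{exposed}, the exposed words of radius $m$ contribute at most $e^{-6\kappa m+o(m)}$ to $H'$. If $t>0$, the slow words of length $n$ contribute at most
\[
\bigl(e^{\kappa-P_*(t)-tL/2}Z_1(t/2)\bigr)^n\,.
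\]
If $t=0$, the horizon is finite and there are no slow words for large $L$. So we can choose $N$ and $L$ such that $HH'<1$.

Words of length at most $8N$ have finite total weight. Let $w\in\cD$ be longer. Any finite family of intervals has a disjoint subfamily covering at least half of its union. So we can write $w=u_0b_1u_1\cdots b_ku_k$, where the $b_i$ are bad and $\sum|b_i|\ge|w|/8$. Then $2\ve|w|\le\kappa\sum|b_i|$, whence
\[
\omega(w)e^{\ve|w|}\le\prod_i\omega(u_i)e^{-\ve|u_i|}\prod_i\omega(b_i)e^{\kappa|b_i|}\,.
\]
The sum over all such decompositions is at most $\sum_kH^{k+1}(H')^k<\infty$.
\end{proof}

Fix such $N$ and $L$. By Lemma~\ref{cuts}(a), the body of every link belongs to $\cD$. A link is determined by its body and its two vertices. So the potential $\Psi=-t\bar\tau-P_*(t)R$ on $\Sigma$ satisfies
\begin{equation}\label{tail}
\sum_{e}\exp\bigl(\sup_{[e]}\Psi+\ve R(e)\bigr)<\infty\,.
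\end{equation}

\begin{lemma}\label{zero}
The pressure of $\Psi$ on $\Sigma$ is zero.
\end{lemma}

\begin{proof}
Let $\cP(s)$ be the pressure of $\Psi+sR$. It is convex, and finite for $s\le\ve$ by \eqref{tail}. So it is continuous at $0$. Let $\Xi(s)$ be the sum of $\omega(w)e^{s|w|}$ over all finite paths in $\cG$, where $w$ is the body of the path. By Lemma~\ref{cyl}(b), $\Xi(s)$ is finite if $\cP(s)<0$, and infinite if $\cP(s)>0$.

A finite path in $\cG$ is determined by its body and its end vertices: extend it to a bi-infinite path and use Lemma~\ref{cuts}(c). So $\Xi(s)<\infty$ for $s<0$, by \eqref{abscissa}. Hence $\cP(0)\le0$.

Suppose that $\cP(0)<0$. Then $\Xi(s)<\infty$ for some $s\in(0,\ve)$. Split an arbitrary admissible word at its cuts. In each piece, all but at most $4N$ positions lie in bad subwords of that piece, by Lemma~\ref{cuts}(a). So each piece is in $\cD$. By \eqref{deep} and Proposition~\ref{graph}, all but at most $2n_0+\#\cV$ of the links form a single path in $\cG$. Thus every admissible word is a concatenation of boundedly many words of $\cD$ and at most one body of a path in $\cG$. Lemma~\ref{key2} now gives $\sum_w\omega(w)e^{s|w|}<\infty$, contradicting \eqref{abscissa}.
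\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Since $\cG$ is strongly connected with finitely many vertices, $\Sigma$ is finitely irreducible in the sense of \cite{MU}. The potential $\Psi$ is H\"older and summable. By Sinai's lemma, it is cohomologous, through a bounded H\"older function, to a potential depending only on $(e_i)_{i\ge0}$. We can therefore apply the theory of Gibbs measures in \cite[Chapter 2]{MU}. With Lemma~\ref{zero}, it gives an ergodic invariant probability measure $\lambda$ on $\Sigma$ with these properties:
\begin{itemize}
\item The measure $\lambda[e_0\cdots e_{n-1}]$ is comparable to $\exp\sum_{i<n}\Psi\circ\sigma^i$ on that cylinder, with uniform constants. The logarithm of the one-sided Jacobian of $\lambda$ is H\"older and cohomologous to $-\Psi$.
\item Every invariant $\lambda'$ with $\int|\Psi|\,d\lambda'<\infty$ satisfies $h_{\lambda'}(\sigma)+\int\Psi\,d\lambda'\le0$, with equality exactly when $\lambda'=\lambda$.
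\end{itemize}
For the second property one needs $\int|\Psi|\,d\lambda<\infty$. This holds because $\int e^{\ve R}\,d\lambda<\infty$, by \eqref{tail}.

\smallskip
\emph{Existence and uniqueness.} Let $\mu_t$ be the probability measure on $\widehat\Sigma\subset X$ which induces $\lambda$. If an ergodic $\mu$ on $\widehat\Sigma$ induces $\lambda'$, the formulas of Abramov and Kac give
\[
h_{\lambda'}(\sigma)+\int\Psi\,d\lambda'=\Bigl(h_\mu(T)-t\int\tau\,d\mu-P_*(t)\Bigr)\int R\,d\lambda'\,.
\]
So $\mu_t$ realises $P_*(t)$, and no other measure on $\widehat\Sigma$ does. In particular $P(t)=P_*(t)$.

Next let $\mu$ be an ergodic measure on $X$ whose typical itineraries have no cuts. For large $K$, position $0$ lies in a bad subword of length at most $K$ with probability greater than $1/2$. By Birkhoff's theorem, almost surely $x_{[0,n)}\in\cD$ for all large $n$. By \eqref{SMB} and Lemma~\ref{key2}, $h_\mu(T)-t\int\tau\,d\mu\le P(t)-\ve$. Finally, measures not carried by $X$ are excluded by Lemma~\ref{hyp}.

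\smallskip
\emph{Support.} Every nonempty open set contains a nonempty cylinder $C(w)$. This cylinder has positive $\srb$ measure, so $w$ occurs in a path of $\cG$. The Gibbs property gives $\mu_t(C(w))>0$.

\smallskip
\emph{Bernoulli property.} By \cite[Theorem 3.1]{Sa}, on a topologically mixing countable Markov shift, an equilibrium measure of a bounded H\"older potential with finite pressure is Bernoulli. This applies to $\mu_t$ and $-t\hat\tau$ on $\widehat\Sigma$, since $\hat\tau$ and $\tau$ have the same integral for every invariant measure.

\smallskip
\emph{Exponential mixing.} Fix a vertex $v$ of $\cG$, and let $R_v\ge1$ be the number of collisions until a link next starts at $v$. The first return loops at $v$ can be concatenated freely. They make the one-sided system a Young tower, whose return map has a Jacobian with H\"older logarithm. The return times have greatest common divisor one, since $\widehat\Sigma$ is topologically mixing.

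By the Gibbs property, given any finite history, the vertex $v$ is visited within the next $\#\cV$ links with probability at least some $c_0>0$. The Gibbs property and \eqref{tail} also give $\int\exp(\ve\sum_{i<k}R\circ\sigma^i)\,d\lambda\le K^k$, for some $K$. Therefore
\[
\lambda(R_v>n)\le C(1-c_0)^{k/\#\cV}+K^ke^{-\ve n}\,,\qquad\forall k\ge1\,.
\]
Taking $k$ to be a small multiple of $n$ shows that the tail is exponential. By \cite[Theorem 3]{Y2}, correlations on such a tower decay exponentially, for one observable which is Lipschitz in the symbolic metric and one which is bounded.

Given $f,g\in C^\beta(M)$, approximate them by functions $f_k,g_k$ of $x_{[-k,k]}$, without increasing their sup norms. By Lemma~\ref{cyl}(b), the errors are at most $C\Lambda^{-\beta k}$ times the H\"older norms. The functions $f_k\circ T^k$ and $g_k\circ T^k$ are defined on the one-sided tower, where their Lipschitz norms are at most $C^k$ times their sup norms. So the correlation of $f$ and $g$ at time $n$ is at most
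\[
C\bigl(\Lambda^{-\beta k}+C^ke^{-c'n}\bigr)\|f\|_{C^\beta}\|g\|_{C^\beta}\,,
\]
for some $c'>0$. Again take $k$ to be a small multiple of $n$. \qed

\subsection{Proof of Corollary~\ref{cormain}}
On $(0,\infty)$, the function $P=P_*$ is continuous and decreases strictly to $-\infty$. By Lemma~\ref{hyp}, it has a unique zero $h>0$.

An ergodic measure of the flow may be carried by orbits without collisions. The flow is then a translation, and the entropy is zero. Otherwise the measure is the suspension of an ergodic $\mu$ with $\int\tau\,d\mu<\infty$, and its entropy is $h_\mu(T)/\int\tau\,d\mu$. By Theorem~\ref{main} at $t=h$, this ratio is at most $h$, with equality exactly when $\mu=\mu_h$. Using the ergodic decomposition, we conclude that $h=\htop(\Phi^1)$ and that $\nu_*$ is the unique MME. It has full support because $\mu_h$ does, and because the orbits with collisions are dense.

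For the Bernoulli property we use \cite[\S\S4--5]{LLS}. That result concerns the suspension of a transitive countable Markov shift under a H\"older roof bounded away from $0$ and $\infty$. It says that an MME of finite entropy is Bernoulli unless the roof is arithmetic. For the roof \eqref{roof}, arithmeticity would mean that $e^{ib\hat\tau}=u/u\circ T$ on $\widehat\Sigma$, for some $b\neq0$ and some continuous circle-valued $u$. This would give an eigenfunction with nonzero frequency for every invariant measure on the suspension. But the suspension carries the Liouville measure, which is mixing by (B3). So $\nu_*$ is Bernoulli.\footnote{Uniqueness also holds among measures which are only $\Phi^1$-invariant. The average of such a maximiser over one unit of time is $\nu_*$, which is ergodic for $\Phi^1$.} \qed

\section{Proof of Theorem~\ref{count}}\label{proofcount}

We now take $t=h$, so that $\Psi=-h\bar\tau$. Call a periodic orbit \emph{coded} if it lies in $\widehat\Sigma$. Coded orbits correspond bijectively to periodic orbits of $\sigma$.

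\subsection{Orbits Which Are Not Coded}

\begin{lemma}\label{negl}
For some $h'<h$, the number of orbits in $\Gamma(s)$ which are not coded is $O(e^{h's})$.
\end{lemma}

\begin{proof}
\emph{Orbits in $X$.} Such an orbit, say with $n$ collisions, has no cuts. We claim that some cyclic rotation of its period word is in $\cD$. We may assume that $n>8N$ and that the period word is not slow. By removing whole periods, we can then choose the slow words which block positions to have length at most $n$. An exposed word longer than $n$ can be shrunk about its centre. So either there is a bad subword with length in $(n/4,n]$, or every position lies in a bad subword of length at most $n/4$. The claim holds in both cases.

For $\zeta\in(0,1)$ and $h'=(1-\zeta/2)h$, H\"older's inequality gives
\[
\sum_{w\in\cD}e^{-h'\tau(w)}\le\Bigl(\sum_{w\in\cD}e^{-h\tau(w)+\ve|w|}\Bigr)^{1-\zeta}\Bigl(\sum_we^{-\frac h2\tau(w)-\frac{1-\zeta}\zeta\ve|w|}\Bigr)^\zeta\,.
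\]
By Lemma~\ref{key2}, this is finite for small $\zeta$. The period word determines the orbit, and its value of $\tau(w)$ is at most $s$. So there are $O(e^{h's})$ such orbits.

\smallskip
\emph{Orbits meeting $\cS$.} We first show that an orbit in $\Gamma(s)$ is determined by a list of the scatterers $\OO^0,\dots,\OO^{n-1}$ which it meets in one period, together with its translation vector $k\in\mathbb Z^2$. Tangential collisions may be omitted from the list.

Indeed, consider the convex function $\sum_{i<n}|z_{i+1}-z_i|$ on $\prod\OO^i$, where $z_n=z_0+k$. At the orbit, its gradient in $z_i$ is $-2\cos\vf_i$ times the outward normal. So the orbit is a minimiser. By strict convexity of the scatterers, every other minimiser has the same $z_i$ whenever $\cos\vf_i>0$. Two orbits with the same data thus have the same corners, and coincide.

Now let $\gamma\in\Gamma(s)$ pass through $y\in\cS$, and take points $y^j\in X$ converging to $y$. Their flow orbits converge to $\gamma$ on bounded time intervals. They have a collision near each non-tangential collision of $\gamma$. So, on such intervals and for large $j$, their flights are shorter than $s+1$.

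Let $m$ be the largest integer such that the flights $-m,\dots,m$ of $y^j$ last at most $s+1$ in total. Along a subsequence, $m$ and the word $y^j_{[-m-1,m+1]}$ are constant. The word $w=y^j_{[-m,m]}$ is exposed, because $y\in\overline{C(w)}$, and $\tau(w)\le s+1$. The longer word covers a full period of $\gamma$. So $\gamma$ is determined by $w$, two further letters, $n$ and $k$. Given $w$, this leaves $O(s^7)$ choices.

Choose $t<h$ so close to $h$ that $P_*(t)<t\tmin$. By Lemma~\ref{exposed}, the sum of $e^{-t\tau(w)}$ over all exposed words is finite. Hence there are $O(s^7e^{ts})$ orbits meeting $\cS$.
\end{proof}

\subsection{Coded Orbits}
Write $\bar\tau_n=\sum_{i<n}\bar\tau\circ\sigma^i$ and $b=\int\bar\tau\,d\lambda$. Let $[u]\subset\Sigma$ be a cylinder fixing $e_{-k},\dots,e_k$. Since $\nu_*$ is Bernoulli, it is mixing. Apply mixing to the flow box $[u]\times[0,\zeta]$, where $\zeta<\tmin$. For $\psi(y)=\max\{\zeta-|y|,0\}$, we obtain
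\begin{equation}\label{mix}
\sum_{n\ge1}\int_{[u]\cap\sigma^{-n}[u]}\psi(\bar\tau_n-s)\,d\lambda\longrightarrow\frac{\lambda[u]^2}b\int\psi\,,\qquad s\to\infty\,.
\end{equation}
By translation and piecewise linear approximation from above and below, \eqref{mix} holds for every continuous $\psi\ge0$ with compact support. Fix such a $\psi$, and put
\[
\Pi_s(G)=\sum_{n\ge1}\ \sum_{\sigma^n\bp=\bp}G(\bp)\,e^{-h\bar\tau_n(\bp)}\,\psi(\bar\tau_n(\bp)-s)\,.
\]
We claim that, for every continuous $G$ on $\Sigma$ with $0\le G\le C\bar\tau$,
\begin{equation}\label{renew}
\lim_{s\to\infty}\Pi_s(G)=\frac1b\int G\,d\lambda\int\psi\,.
\end{equation}

Fix $k$. By \eqref{tail}, the terms with $n\le2k$ tend to zero as $s\to\infty$, both here and in \eqref{mix}. We discard them. For $n>2k$, the set $[u]\cap\sigma^{-n}[u]$ is partitioned by the cylinders $E_\bp$ on the coordinates $[-k,n+k]$ of the points $\bp\in[u]$ with $\sigma^n\bp=\bp$. Since $\bar\tau$ and the logarithm of the Jacobian are H\"older, there is $\vartheta<1$ such that
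\[
\lambda(E_\bp)=\lambda[u]\,e^{-h\bar\tau_n(\bp)}\bigl(1+O(\vartheta^k)\bigr)\,,\qquad\bar\tau_n=\bar\tau_n(\bp)+O(\vartheta^k)\ \text{ on }E_\bp\,.
\]
By \eqref{mix}, the upper and lower limits of $\Pi_s(1_{[u]})$ are therefore both $b^{-1}\lambda[u]\,(\int\psi+o(1))$, where $o(1)\to0$ as $k\to\infty$, uniformly in $u$.

To sum over $u$, we need a uniform bound. Let $E'_\bp\subset[u]$ be the cylinder of $\bp$ on the coordinates $[-k,n-k)$. For fixed $n$, these cylinders are disjoint. We have $e^{-h\bar\tau_n(\bp)}\le C\lambda(E'_\bp)$, and $\bar\tau_n\circ\sigma^{-k}=\bar\tau_n(\bp)+O(1)$ on $E'_\bp$. Since $\bar\tau\ge\tmin$, each point of $\Sigma$ has boundedly many $n$ with $\bar\tau_n\circ\sigma^{-k}=s+O(1)$. So the terms with $n>2k$ contribute at most $C\lambda[u]$ to $\Pi_s(1_{[u]})$, for all $s$.

Now bound $G$ on each $[u]$ by its supremum and its infimum. Let $s\to\infty$ and then $k\to\infty$, using dominated convergence with $\int\bar\tau\,d\lambda<\infty$. This proves \eqref{renew}.

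\smallskip
Let $f\ge0$ be continuous on the phase space, and take $G(\be)=\int_0^{\bar\tau(\be)}f(\Phi^y\pi\be)\,dy$. Then \eqref{renew} reads
\[
\sum_{\gamma\ \mathrm{coded}}\ \sum_{j\ge1}e^{-hj|\gamma|}\,\psi(j|\gamma|-s)\int_\gamma f\longrightarrow\int f\,d\nu_*\int\psi\,.
\]
With $f=1$, the terms $j=1$ show that there are $O(e^{hs}/s)$ coded orbits of length at most $s$. So the terms $j\ge2$ contribute $O(s^2e^{-hs/2})$. Approximating $e^{hy}1_{(-K,0]}(y)$ from above and below by functions $\psi$, we get, for each $K>0$,
\[
hse^{-hs}\sum_{\substack{\gamma\ \mathrm{coded}\\ s-K<|\gamma|\le s}}\frac1{|\gamma|}\int_\gamma f\longrightarrow(1-e^{-hK})\int f\,d\nu_*\,.
\]
With this normalisation, the shorter coded orbits contribute $O(e^{-hK})$. Let $K\to\infty$ and apply Lemma~\ref{negl}. Taking $f=1$ gives the first claim of Theorem~\ref{count}, and linearity gives the second. \qed

\begin{remark}[Condition \eqref{sparse} can fail]\label{fails}
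Start from a finite horizon table, and add a small disc tangent to an orbit of period two. Half of the collisions of this orbit are now tangential, so $s_0\ge1/2$. Away from this orbit, add two more discs of fixed size, at distance $\delta$ from each other and at a distance bounded below from the other scatterers. For small $\delta$ we have $\tmin=\delta$.

An orbit of length at most $s$ has at most $s/\delta$ flights. At most $Cs$ of them are not between the two close discs, and each of these has at most $C$ possible targets, with $C$ independent of $\delta$. By the proof of Lemma~\ref{negl}, the list of scatterers determines a periodic orbit. Counting these lists gives $\log\#\Gamma(s)\le C's\log(1/\delta)$ for large $s$. So Theorem~\ref{count} gives $h\tmin=O(\delta\log(1/\delta))$, and \eqref{sparse} fails for small $\delta$.
\end{remark}

\begin{thebibliography}{BCD}

\bibitem[BCD]{BCD} V. Baladi, J. Carrand and M. Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, arXiv:2209.00982.

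\bibitem[BD]{BD} V. Baladi and M. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. \textbf{33} (2020), 381--449.

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, preprint, 2025.

\bibitem[Ca1]{Ca1} J. Carrand, \emph{A family of natural equilibrium measures for Sinai billiard flows}, arXiv:2208.14444.

\bibitem[Ca2]{Ca2} J. Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.

\bibitem[Ch]{Ch} N. Chernov, \emph{Decay of correlations and dispersing billiards}, J. Stat. Phys. \textbf{94} (1999), 513--556.

\bibitem[CM]{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

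\bibitem[Cl]{Cl} V. Climenhaga, \emph{Specification and towers in shift spaces}, Comm. Math. Phys. \textbf{364} (2018), 441--504.

\bibitem[CD]{CD} V. Climenhaga and J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem[CT]{CT} V. Climenhaga and D. Thompson, \emph{Unique equilibrium states for flows and homeomorphisms with non-uniform structure}, Adv. Math. \textbf{303} (2016), 745--799.

\bibitem[DK]{DK} M. Demers and A. Korepanov, \emph{Rates of mixing for the measure of maximal entropy of dispersing billiard maps}, arXiv:2204.04684.

\bibitem[DL]{DL} M. Demers and C. Liverani, \emph{Recent progress in the application of transfer operators to dispersing billiards}, arXiv:2606.10155.

\bibitem[Kn]{Kn} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. \textbf{148} (1998), 291--314.

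\bibitem[LLS]{LLS} F. Ledrappier, Y. Lima and O. Sarig, \emph{Ergodic properties of equilibrium measures for smooth three dimensional flows}, Comment. Math. Helv. \textbf{91} (2016), 65--106.

\bibitem[LOP]{LOP} Y. Lima, D. Obata and M. Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, arXiv:2405.04676.

\bibitem[Ma]{Ma} G. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, 2004.

\bibitem[MU]{MU} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.

\bibitem[Sa]{Sa} O. Sarig, \emph{Bernoulli equilibrium states for surface diffeomorphisms}, J. Mod. Dyn. \textbf{5} (2011), 593--608.

\bibitem[Si]{Si} Ya. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys \textbf{25} (1970), 137--189.

\bibitem[Y1]{Y1} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998), 585--650.

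\bibitem[Y2]{Y2} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. \textbf{110} (1999), 153--188.

\end{thebibliography}

\end{document}
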